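\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\on}{\operatorname}
\newcommand{\Fuk}{\on{Fuk}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\End}{\on{End}}
\newcommand{\Map}{\on{Map}}
\newcommand{\Symp}{\on{Symp}}
\newcommand{\Sym}{\on{Sym}}
\newcommand{\Cl}{\on{Cl}}
\newcommand{\MF}{\on{MF}}
\newcommand{\Jac}{\on{Jac}}
\newcommand{\wt}{\on{wt}}
\newcommand{\step}[1]{\vskip .1in \noindent {\em #1}}

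\begin{document}

\title[Fukaya categories of moduli spaces of bundles]{Floer field theory and Fukaya categories of moduli spaces of bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use the Lagrangian correspondences of elementary bordisms to study the Fukaya category of the moduli space of rank two, odd degree bundles on a surface. In every genus we find generators for all summands, and identify the summands for the second largest eigenvalues with the Fukaya category of the surface, up to a Clifford factor and a rescaling. This was known in genus two by work of Smith. As an application, the symplectic mapping class group of the moduli space maps onto the mapping class group of the surface.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In this paper we use Floer field theory, in the sense of Wehrheim-Woodward \cite{ww:tangles,ww:field}, to compute part of the Fukaya category of a moduli space of flat bundles. Let $\Sigma_g$ be a closed oriented surface of genus $g$, and
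\[ N_g = \Bigl\{ (A_1,B_1,\ldots,A_g,B_g) \in SU(2)^{2g} \ \Big| \ \prod_{j=1}^g [A_j,B_j] = -I \Bigr\} / SU(2) .\]
This monotone symplectic manifold is the moduli space of stable rank two bundles with a fixed determinant of odd degree. Its Fukaya category has a summand $\Fuk(N_g,w)$ for each eigenvalue $w$ of quantum multiplication by the first Chern class. According to Mu\~noz \cite{mu:ring,mu:qh} the eigenvalues are
\begin{equation} \label{eq:spec}
w = \pm 8k \, i^{\,g-1-k}, \quad k = 0,\ldots,g-1,
\end{equation}
and the generalized eigenspace has the dimension of $H^*(\Sym^{g-1-k}\Sigma_g)$. One therefore expects the summands to be Fukaya categories of symmetric products; see Smith \cite{sm:qu} and Belmans-Galkin-Mukhopadhyay \cite{bgm:dec} for this circle of ideas. In particular the summands with $k = g-2$ should recover the Fukaya category of the surface itself. Smith \cite{sm:qu} proved this for $g=2$, where $N_2$ is an intersection of two quadrics. To our knowledge the problem has been open in every higher genus, and our goal is to settle it.

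We start from the fact that attaching a two-handle along a non-separating curve $\gamma$ gives a Lagrangian correspondence $L_\gamma \subset N_{g-1}^- \times N_g$, and so a functor
\[ F_\gamma : \Fuk(N_{g-1},w) \to \Fuk(N_g,w) \]
for suitable background classes. An eigenvalue that is second largest in genus $g$ is largest in genus $g-1$. The source of $F_\gamma$ is then semisimple, and the functor amounts to a single object $X_\gamma$. The Cerf relations among the correspondences compute the morphisms between these objects for curves meeting at most once.

Two difficulties remain. The first is to show that these objects generate. To compare twists on moduli spaces with different numbers of markings, Wehrheim-Woodward \cite[Section 5.2]{ww:tangles} regard the diagonal and the graph of a twist as objects of the Fukaya category of a product, and transport them by the product of two elementary correspondences. We use the same device to transport a resolution of the diagonal from one genus to the next. The second difficulty is that we cannot count the polygons defining the higher compositions. Instead we classify all $\Z_2$-graded $A_\infty$ structures on a chain of $2g$ such objects, and single out the right one by the size of its Hochschild homology.

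The statement needs some notation. Categories are $\C$-linear and $\Z_2$-graded. We write $D^\pi \cA$ for the split-closed derived category, and $\cA \simeq \cB$ if the split-closed triangulated envelopes are quasi-equivalent. Let $\Cl_n$ be the Clifford superalgebra of a non-degenerate form on $\C^n$; for $n$ even, $\cA \otimes \Cl_n \simeq \cA$. For $s \in \C^\times$ the {\em rescaling} $\cA^{(s)}$ has compositions $s^{d-2}\mu^d$. Rescaling does not change $D^\pi\cA$ as a $\C$-linear triangulated category, since on the two-periodic $\Z$-graded category it is undone by multiplying by a power of $s$ in each degree. Finally $\Fuk(\Sigma_g)$ is the Fukaya category of balanced curves, as in Seidel \cite{se:g2}.

\begin{theorem} \label{thm:main} {\rm (The surface as a summand of its moduli space)}
Let $g \ge 2$ and $w = \pm 8(g-2)i$. There exists $s \in \C^\times$ such that
\[ \Fuk(N_g,w) \simeq \Fuk(\Sigma_g)^{(s)} \otimes \Cl_g . \]
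In particular, for $g$ even the triangulated categories $D^\pi\Fuk(N_g,w)$ and $D^\pi \Fuk(\Sigma_g)$ are equivalent.
\end{theorem}

The Clifford factor cannot be omitted. For $g$ odd the Euler form of $\Fuk(N_g,w)$ is symmetric, while that of the surface is skew and non-zero. The generation part of the argument applies to all eigenvalues.

\begin{theorem} \label{thm:gen} {\rm (Generators for all summands)}
Let $g \ge 2$ and let $w$ be an eigenvalue with $|w| = 8k$. Then $\Fuk(N_g,w)$ is split-generated by finitely many Lagrangians, each an iterated $S^3$-bundle over a torus of dimension $3k$. It is homologically smooth, and there is an isomorphism of rings
\[ QH^*(N_g) \cong \bigoplus_w HH^*(\Fuk(N_g,w)) .\]
\end{theorem}

We do not identify the summands with $k < g-2$ with Fukaya categories of symmetric products, and we do not compute the constant $s$.

\begin{remark}
We comment on earlier work and on the origin of the methods. Smith \cite{sm:qu} also embeds $\Fuk(\Sigma_g)$ in the derived Fukaya category of an intersection of two quadrics in $\mathbb{P}^{2g+1}$; this variety is $N_g$ only for $g=2$. For coherent sheaves, the analogue of Theorem \ref{thm:main} is due to Narasimhan \cite{na:der} and Fonarev-Kuznetsov \cite{fk:der}, and was extended to symmetric products by Tevelev-Torres \cite{tt:bgmn}.

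The tori in Theorem \ref{thm:gen} are those of Belmans-Galkin-Mukhopadhyay \cite{bgm:symp}. The one-dimensionality of the top eigenspace is also the basis of Kronheimer-Mrowka's excision theorem \cite{km:sut}. The idea of deducing generation from a positive relation among Dehn twists is Seidel's \cite{se:quartic}; it was combined with resolutions of the diagonal in \cite{as:torus,sm:qu}. Moduli of $\Z$-graded $A_\infty$ structures on algebras like ours were related to unfoldings of singularities by Lekili-Perutz \cite{lp:torus} and Lekili-Ueda \cite{lu:mod}. Seidel \cite{se:g2} and Efimov \cite{ef:hms} used normal forms of singularities to determine $\Fuk(\Sigma_g)$.
\end{remark}

In the last section we apply Theorem \ref{thm:main} to symplectic mapping classes. Let $\Sigma_g^\circ$ be the complement of an open disk in $\Sigma_g$. Its mapping class group acts on $N_g$ by symplectomorphisms.

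\begin{theorem} \label{thm:map} {\rm (Symplectic mapping classes determine mapping classes)}
For $g \ge 3$ there is a homomorphism $r$ such that the composition
\[ \Map(\Sigma_g^\circ) \to \pi_0\Symp(N_g) \xrightarrow{\ r \ } \Map(\Sigma_g) \]
is the surjection given by capping the boundary.
\end{theorem}

\begin{remark}
The action on $N_g$ factors through an extension of $\Map(\Sigma_g)$ by $H^1(\Sigma_g;\Z_2)$. Daemi-Scaduto \cite{ds:faithful} proved that this extension injects into $\pi_0\Symp(N_g)$, using instanton homology and a version of the Atiyah-Floer conjecture; see \cite{ds:punct} for punctured surfaces. Theorem \ref{thm:map} recovers injectivity modulo the finite subgroup, and in addition assigns a mapping class to every symplectomorphism. Its proof uses the classification of spherical objects by Auroux-Smith \cite{aus:sph}.
\end{remark}

The paper is organized as follows. Section \ref{sec:functors} collects the results on Fukaya categories and quilts that we use. Section \ref{sec:flat} describes the moduli spaces and their elementary correspondences. In Section \ref{sec:gen} we resolve the diagonal and prove Theorem \ref{thm:gen}. Section \ref{sec:chains}, which is purely algebraic, contains the classification of chains. Section \ref{sec:surface} combines these results to prove Theorems \ref{thm:main} and \ref{thm:map}.

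\section{Fukaya categories and correspondences} \label{sec:functors}

In this section we state the known results from monotone Floer theory on which the paper relies. The notation $\Hom$ refers to the cohomology of a morphism complex, in both degrees.

\subsection{Monotone Fukaya categories}

\begin{definition}
\begin{enumerate}
\item {\rm (Backgrounds)} A {\em background} is a compact, simply connected, spin, monotone symplectic manifold $M$ together with a class $b \in H^2(M;\Z_2)$. The monotonicity constant is the same throughout.
\item {\rm (Branes)} A {\em brane} is a compact, connected, oriented, monotone Lagrangian $Y \subset M$ with a relative spin structure for $b$ and a rank one complex local system. Its {\em disk invariant} $w(Y)$ is the count of Maslov index two disks through a generic point, weighted by holonomy. The branes with invariant $w$ are the objects of $\Fuk(M,w)$. A simply connected Lagrangian has at most one brane structure, up to shift.
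\item {\rm (Eigenspaces)} The ring $QH(M)$ is quantum cohomology over $\C$, in which a sphere $u$ has weight $(-1)^{\langle b,u\rangle}$. We write $QH(M)_w$ for the generalized $w$-eigenspace of multiplication by $c_1(M)$, and $e_w$ for its unit.
\end{enumerate}
\end{definition}

\begin{theorem} \label{thm:fuk} {\rm (Basic properties, \cite{sh:fano,oh:ss,cho})}
\begin{enumerate}
\item \label{eigen} The ring $QH(M)$ acts on the morphism spaces of $\Fuk(M,w)$, and $e_w$ acts as the identity. In particular the disk invariant of a non-zero object is an eigenvalue.
\item \label{duality} The diagonal bimodule of $\Fuk(M,w)$ is isomorphic to its linear dual, shifted by $\dim(M)/2$. Thus there are graded symmetric traces of this parity for which the composition pairings
\[ \Hom(Y',Y) \otimes \Hom(Y,Y') \to \End(Y) \to \C \]
are perfect, and Hochschild cohomology is dual to Hochschild homology.
\item \label{oh} One has $\dim HF(Y,Y) \le \dim H^*(Y)$. Suppose that $Y$ is an $n$-torus, and that its local system is a non-degenerate critical point of the disk invariant as a function of the local system. Then $HF(Y,Y) \cong \Cl_n$.
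\end{enumerate}
\end{theorem}

\subsection{Fibered correspondences}

We compose correspondences from left to right, and write $L^t$ for the transpose of $L$.

\begin{definition} {\rm (Fibered correspondences)}
A simply connected brane $L \subset B^- \times M$ of minimal Maslov number at least four is {\em fibered} if it embeds in $M$ and the projection $p: L \to B$ is a fiber bundle with simply connected fibers.
\end{definition}

For any brane $Y \subset B$ the composition $Y \circ L = p^{-1}(Y) \subset M$ is transverse and embedded. It is monotone, because any loop in it bounds a disk in $L$, and $p$ preserves the area and Maslov index of such a disk.

\begin{theorem} \label{thm:quilt} {\rm (Composition and functors, \cite{ww:comp,mww}, \cite[Section 4]{ww:tangles})}
Quilted Floer cohomology is unchanged when two consecutive correspondences are replaced by their composition, provided that this is transverse, embedded and monotone. A fibered correspondence $L$ defines for each $w$ an $A_\infty$ functor
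\[ F_L: \Fuk(B,w) \to \Fuk(M,w), \quad Y \mapsto Y \circ L .\]
\end{theorem}

\begin{remark} {\rm (On the hypotheses)}
The functor of \cite{mww} takes values in generalized Lagrangians; here each value is isomorphic to its geometric composition. Non-zero disk invariants are treated in \cite[Section 4]{ww:tangles}. There the Lagrangians are taken simply connected in order to obtain the area-index relation for quilts. Here that relation holds because the ambient manifolds are simply connected. Local systems weight each quilt by a holonomy that depends only on its homotopy class, and do not affect the proofs.
\end{remark}

\subsection{The diagonal}

Let
\[ \cP(M) = D^\pi \Fuk(M^- \times M,0), \]
with background class $(b,b)$. It contains the diagonal $\Delta$ and the graph $\Gamma(\varphi)$ of each symplectomorphism preserving $b$. It also contains $Y \times Y'$ whenever $w(Y) = w(Y')$, with the dual brane structure on the first factor. If this common value is $w$, we call $Y \times Y'$ a {\em product of type $w$}.

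\begin{theorem} \label{thm:prod} {\rm (Correspondences as bimodules, \cite{mww,as:torus,sm:qu})}
\begin{enumerate}
\item \label{prodhom} There is a ring isomorphism $\End(\Delta) \cong QH(M)$. For a correspondence $Z$, the space $\Hom(Y\times Y',Z)$ is, up to shift and duality, the quilted group $HF(Y,Z,Y'^t)$. For $Z = \Delta$ this identification respects the action of $QH(M)$. Products of different types are orthogonal.
\item \label{bimod} For each $w$ there is an exact functor from $\cP(M)$ to the derived category of $\Fuk(M,w)$-bimodules, whose value on $Z$ has the groups $HF(Y,Z,Y'^t)$ as cohomology. It maps $\Delta$ and $\Gamma(\varphi)$ to the diagonal bimodule and the graph bimodule of $\varphi$. It maps a product of type $w$ to the tensor product of the Yoneda modules of its factors, and is fully faithful on these products.
\end{enumerate}
\end{theorem}

The idempotents $e_w$ split the diagonal as $\Delta = \bigoplus_w \Delta_w$. By Theorem \ref{thm:fuk} \eqref{eigen}, the summand $\Delta_w$ is orthogonal to products of every other type.

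\begin{lemma} \label{lem:res} {\rm (Consequences of a resolution, cf.\ \cite{as:torus,sm:qu})}
Suppose that $\Delta_w$ is split-generated by products $Y_j \times Y_j'$ of type $w$. Then each of the families $(Y_j)$ and $(Y_j')$ split-generates $\Fuk(M,w)$. This category is homologically smooth, and
\[ HH^*(\Fuk(M,w)) \cong QH(M)_w .\]
\end{lemma}

\begin{proof}
Apply the functor of Theorem \ref{thm:prod} \eqref{bimod}. The summands $\Delta_v$ with $v \ne w$ become acyclic, so $\Delta_w$ becomes the diagonal bimodule. The latter is therefore split-generated by tensor products of Yoneda modules, which is smoothness. Inserting an object in either variable shows that its Yoneda module is split-generated by those of the corresponding family. The functor remains fully faithful on the thick subcategory generated by the products, and so identifies $\End(\Delta_w)$ with the endomorphisms of the diagonal bimodule.
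\end{proof}

\section{Flat bundles and elementary bordisms} \label{sec:flat}

In this section we describe the geometric input: the eigenvalues, a torus for each of the largest ones, and the correspondences relating consecutive genera.

\subsection{Moduli spaces for closed surfaces}

We regard $N_g$ as the space of conjugacy classes of representations $\rho:\pi_1(\Sigma_g^\circ) \to SU(2)$ with boundary holonomy $-I$. The space $N_0$ is empty and $N_1$ is a point. For $g \ge 2$ the manifold $N_g$ is simply connected of dimension $6g-6$, and $H_2(N_g;\Z) \cong \Z$ is generated by a sphere of Chern number two. The Atiyah-Bott form is monotone, with a constant independent of $g$.

There are two background classes. The theorems in the introduction refer to $b=0$, but the induction uses both. Choose $\kappa \in \C$ with $\kappa^2 = 1$ if $b=0$, and $\kappa^2=-1$ otherwise.

\begin{theorem} \label{thm:munoz} {\rm (Eigenvalues, \cite{mu:ring,mu:qh}; see also \cite{bgm:dec})}
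Let $g \ge 1$. The eigenvalues of $c_1(N_g)$ on $QH(N_g)$ are $\kappa$ times the $2g-1$ numbers \eqref{eq:spec}. Each $QH(N_g)_w$ is a local ring. Its dimension is $1$ if $|w| = 8(g-1)$, and $2g+2$ if $|w| = 8(g-2)$.
\end{theorem}

The references treat $b=0$. The other class changes the sign of the quantum parameter, which has degree four, and so gives an isomorphic ring with $c_1$ multiplied by $\kappa$. We call an eigenvalue {\em extremal} if $|w| = 8(g-1)$.

\begin{theorem} \label{thm:bgm} {\rm (Tori for graphs, \cite{bgm:symp})}
For each $g\ge 2$ there is a monotone Lagrangian torus $T \subset N_g$ whose disk invariant for $b=0$, as a function of the local system, is the graph potential of a trivalent graph of genus $g$.
\end{theorem}

We need only the following description of the graph potential. Each of the $2g-2$ vertices contributes four monomials with coefficient one, whose exponents sum to zero. Together the exponents span $H_1(T;\mathbb{R})$.

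\begin{corollary} \label{cor:torus} {\rm (Extremal branes)}
For $g \ge 1$, either background class, and each extremal $w$, there is a brane $T_w \subset N_g$ supported on a torus with
\[ w(T_w) = w, \quad HF(T_w,T_w) \cong \Cl_{3g-3} .\]
\end{corollary}

\begin{proof}
For $g=1$ take the point. For $g \ge 2$, the description above shows that the trivial local system is a critical point of the graph potential, with value $8(g-1)$ and positive definite Hessian in logarithmic coordinates.

The integral generator of $H^2(N_g)$ vanishes on $T$, being proportional to the symplectic class. So $T$ is relatively spin for either $b$. Passing from $0$ to $b$ changes the signs of disks by a character $\epsilon$ of $H_2(N_g,T)$ whose value on the generator of $H_2(N_g)$ is $\kappa^2$. That generator has Maslov index $I=4$. Hence the character $\epsilon \kappa^{I/2}$ factors through $H_1(T)$ and defines a local system. Twisting by it multiplies the original potential by $\kappa$. The two choices of $\kappa$ give the two extremal eigenvalues, and Theorem \ref{thm:fuk} \eqref{oh} gives the Floer cohomology.
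\end{proof}

\subsection{Correspondences for curves}

\begin{definition} {\rm (Elementary correspondences)}
Let $g \ge 2$, let $\gamma \subset \Sigma_g^\circ$ be a simple closed curve that is non-separating, and set
\[ C_\gamma = \{ [\rho] \in N_g \ | \ \rho(\gamma) = -I \} .\]
Choose standard generators with $A_1 = \rho(\gamma)$. Forgetting $A_1$ and $B_1$ makes $C_\gamma$ an $S^3$-bundle over $N_{g-1}$. Let $L_\gamma \subset N_{g-1}^- \times N_g$ be the resulting correspondence. An {\em elementary correspondence} is the image of some $L_\gamma$ under a product of symplectomorphisms of $N_{g-1}$ and $N_g$.
\end{definition}

Up to the symplectic action of $H^1(\Sigma_g;\Z_2)$, which changes signs of holonomies, $L_\gamma$ is the Lagrangian assigned in \cite{ww:field} to the two-handle along $\gamma$. A different choice of generators changes it by a symplectomorphism of $N_{g-1}$.

An elementary correspondence $L$ is simply connected, with Maslov numbers divisible by four. The Gysin sequence gives $H^2(L;\Z_2) \cong H^2(N_{g-1};\Z_2)$. So for each background class on $N_g$ there is a unique one on $N_{g-1}$ for which $L$ is relatively spin. This class does not depend on $L$, since all elementary correspondences are related by symplectomorphisms. We always give $N_{g-1}$ this induced class, so that $L$ is a fibered correspondence.

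\begin{lemma} \label{lem:cerf} {\rm (Cerf relations, cf.\ \cite{ww:field})}
Let $\gamma,\gamma'$ be non-separating curves. In the following cases $L_\gamma \circ L_{\gamma'}^t$ is transverse and embedded.
\begin{enumerate}
\item \label{cancel} {\rm (Cancellation)} If the curves meet transversally in one point, then the composition is the graph of a symplectomorphism of $N_{g-1}$.
\item \label{switch} {\rm (Reversal)} If the curves are disjoint with connected complement, then the composition is empty for $g=2$. For $g \ge 3$ it equals $K^t \circ K'$ for elementary correspondences $K,K' \subset N_{g-2}^- \times N_{g-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The fiber product is $C_\gamma \cap C_{\gamma'}$. For suitable generators it is $\{A_1=B_1=-I\}$ in the first case and $\{A_1=A_2=-I\}$ in the second. On this set the commutators of the remaining handles have product $-I$, which is impossible if no handle remains. Otherwise $SO(3)$ acts freely on the holonomies of the remaining handles, and the product of their commutators is a submersion. So the holonomies of the handles containing $\gamma,\gamma'$ can be varied freely, which gives transversality.

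In the first case both projections identify the intersection with $N_{g-1}$. In the second case the intersection is a bundle over $N_{g-2}$ with fiber coordinates $(B_1,B_2)$, and each projection forgets one of them. Since the action on the remaining holonomies is free, the two projections embed the intersection as the fiber product over $N_{g-2}$ of two $S^3$-bundles. This is $K^t \circ K'$.
\end{proof}

\begin{corollary} \label{cor:nonzero}
If $L$ is elementary and $Y \subset N_{g-1}$ is a non-zero object, then $F_L Y$ is non-zero.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:cerf} \eqref{cancel} there is an elementary $L'$ with $L \circ L'^t = \Delta$. Theorem \ref{thm:quilt} gives $HF(F_LY,F_{L'}Y) \cong HF(Y,Y) \ne 0$.
\end{proof}

If $L,L'$ are elementary, then $L \times L'$ is a fibered correspondence from $N_{g-1}^- \times N_{g-1}$ to $N_g^- \times N_g$. It defines an exact functor from $\cP(N_{g-1})$ to $\cP(N_g)$ with
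\begin{equation} \label{eq:push}
F_{L \times L'}(\Delta) = L^t \circ L', \quad F_{L\times L'}(Y \times Y') = F_LY \times F_{L'}Y' .
\end{equation}

\subsection{Dehn twists}

\begin{theorem} \label{thm:tri} {\rm (Exact triangle, \cite{ww:tri})}
The Dehn twist $t_\gamma$ along a non-separating curve acts on $N_g$, up to Hamiltonian isotopy and inversion, as the fibered Dehn twist along $C_\gamma$. Up to shifts there is an exact triangle in $\cP(N_g)$
\[ L_\gamma^t \circ L_\gamma \to \Delta \xrightarrow{\ \sigma_\gamma \ } \Gamma(\tau_\gamma) .\]
Here $\tau_\gamma$ is the action of $t_\gamma^{\pm 1}$, with a sign that depends only on conventions.
\end{theorem}

In \cite{ww:tri} the first term is the generalized correspondence $(L_\gamma^t,L_\gamma)$, which we have replaced by its embedded composition. We will not need any description of the maps. The twist multiplies $B_1$ by $A_1^{\pm1}$, so it preserves $C_\gamma$ and covers the identity of $N_{g-1}$. Hence for any brane $Y$, up to shift,
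\begin{equation} \label{eq:fix} \tau_\gamma(F_{L_\gamma} Y) \cong F_{L_\gamma} Y . \end{equation}

Fix a chain $\gamma_1,\ldots,\gamma_{2g} \subset \Sigma_g^\circ$, in which consecutive curves meet once and the others are disjoint. Any two disjoint members have connected complement. We abbreviate the associated data by $L_j, F_j,\tau_j,\sigma_j$. By Lemma \ref{lem:cerf} \eqref{cancel}, we may adjust $L_2,L_3,\ldots$ in turn by symplectomorphisms of $N_{g-1}$ so that
\begin{equation} \label{eq:norm} L_j \circ L_{j+1}^t = \Delta, \quad j = 1,\ldots,2g-1 .\end{equation}
The boundary twist acts trivially on $N_g$. So the chain relation \cite{fm:primer} gives
\begin{equation} \label{eq:chain} (\tau_1 \cdots \tau_{2g})^{4g+2} = \on{Id} .\end{equation}
This holds for either sign in Theorem \ref{thm:tri}, since the reverse of a chain is a chain.

\section{Resolution of the diagonal} \label{sec:gen}

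In this section we prove Theorem \ref{thm:gen} by induction on the genus.

\begin{definition} {\rm (Standard branes)}
A brane in $N_g$ is {\em standard} if it is one of the tori $T_w$ of Corollary \ref{cor:torus}, or has the form $F_LY$ with $L$ elementary and $Y \subset N_{g-1}$ standard.
\end{definition}

\begin{lemma} \label{lem:std}
Standard branes are non-zero, and every eigenvalue is the disk invariant of a standard brane. For $g \ge 2$, the eigenvalues for $N_{g-1}$ are the non-extremal eigenvalues for $N_g$.
\end{lemma}

\begin{proof}
Non-vanishing follows from Corollaries \ref{cor:torus} and \ref{cor:nonzero}. By induction and Theorem \ref{thm:fuk} \eqref{eigen}, each of the $2g-3$ eigenvalues for $N_{g-1}$ is then an eigenvalue for $N_g$, realized by a standard brane. These have absolute value at most $8(g-2)$, so they are all of the $2g-3$ non-extremal eigenvalues. The tori realize the other two.
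\end{proof}

\begin{lemma} \label{lem:ext} {\rm (Extremal summands)}
If $w$ is extremal, then $\Delta_w$ is a summand of a shift of $T_w \times T_w$.
\end{lemma}

\begin{proof}
The space $\Hom(\Delta_w,T_w\times T_w)$ has the dimension of $HF(T_w,T_w)$, so it contains a non-zero homogeneous element $f$. By Theorem \ref{thm:fuk} \eqref{duality} there is a homogeneous morphism $f'$ in the other direction with $f'f \ne 0$. Since $\End(\Delta_w) = QH(N_g)_w = \C$, the composition $f'f$ is invertible.
\end{proof}

\begin{proposition} \label{prop:ind} {\rm (Raising the genus)}
Let $g \ge 2$. Suppose that for each eigenvalue $v$ for $N_{g-1}$, the object $\Delta_v \in \cP(N_{g-1})$ is split-generated by a finite set $\mathcal{S}_v$ of products of type $v$. Then for each non-extremal $w$, the object $\Delta_w \in \cP(N_g)$ is split-generated by finitely many products
\begin{equation} \label{eq:gens}
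F_jY \times \varphi(F_jY'), \quad Y \times Y' \in \mathcal{S}_w, \quad 1 \le j \le 2g, \quad \varphi \in \Symp(N_g) .
\end{equation}
\end{proposition}

\begin{proof}
We use the chain relation to construct an endomorphism of the diagonal, and cancellation to show that it is nilpotent on $\Delta_w$. Let $\cT_w$ be the thick subcategory generated by the objects \eqref{eq:gens}. These subcategories are mutually orthogonal. Let $\cT$ be their sum.

\step{Step 1: There is a homogeneous $\sigma \in \End(\Delta)$ that factors through $\sigma_1$ and has cone in $\cT$.}
Write the word \eqref{eq:chain} as $\tau_{j_1}\cdots\tau_{j_l}$, with $j_1 = 1$, and let $\varphi_a$ be the product of its first $a$ letters. Applying the symplectomorphism $1 \times \varphi_{a-1}$ to the triangle for $\gamma_{j_a}$ gives a morphism
\[ \Gamma(\varphi_{a-1}) \to \Gamma(\varphi_a) \]
whose cone is a shift of $L^t \circ L'$, where $L = L_{j_a}$ and $L' = (1 \times \varphi_{a-1})L$. By \eqref{eq:push} and the hypothesis, this cone lies in $\cT$. Let $\sigma$ be the composition of these $l$ morphisms. Since $\varphi_l$ is the identity and the diagonal is simply connected, the target of $\sigma$ is a shift of $\Delta$. The cone of $\sigma$ lies in $\cT$ by the octahedral axiom.

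\step{Step 2: The element $e_w\sigma \in QH(N_g)_w$ is not invertible.}
By Lemma \ref{lem:std} there is a non-zero brane $Y \subset N_{g-1}$ with invariant $w$. Let $Q = F_1Y \times F_2Y$. Suppose that $e_w\sigma$ is invertible. Then $\sigma$ acts invertibly on $\Hom(Q,\Delta) = \Hom(Q,\Delta_w)$, so
\[ (\sigma_1)_* : \Hom(Q,\Delta) \to \Hom(Q,\Gamma(\tau_1)) \]
is injective. Its source and target have the dimensions of $HF(F_1Y,F_2Y)$ and $HF(\tau_1F_1Y,F_2Y)$, which agree by \eqref{eq:fix}. So $(\sigma_1)_*$ is bijective, and Theorem \ref{thm:tri} implies $\Hom(Q,L_1^t\circ L_1) = 0$. On the other hand, by Theorem \ref{thm:quilt} and \eqref{eq:norm} this space has the dimension of
\[ HF(Y,L_1,L_1^t,L_1,L_2^t,Y^t) \cong HF(Y,L_1,L_1^t,Y^t) \cong HF(F_1Y,F_1Y) .\]
The last group is non-zero by Corollary \ref{cor:nonzero}, a contradiction.

\step{Step 3: Conclusion.}
The ring $QH(N_g)_w$ is local and finite-dimensional, so $e_w \sigma^n = 0$ for some $n$. The cone of $\sigma^n$ lies in $\cT$ and has $\Delta_w$ as a summand. Thus $\Delta_w \in \cT$. It is orthogonal to $\cT_v$ for $v \ne w$, and so lies in $\cT_w$. Only finitely many of the objects \eqref{eq:gens} were used.
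\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
Starting from the point $N_1$, Lemma \ref{lem:ext} and Proposition \ref{prop:ind} show that each $\Delta_w$ is split-generated by finitely many products of standard branes with invariant $w$. If $|w| = 8k$, such a brane is obtained from a torus in $N_{k+1}$ by forming $g-1-k$ successive $S^3$-bundles. Now apply Lemma \ref{lem:res}.
\end{proof}

\section{Chains of odd spherical objects} \label{sec:chains}

In this section we show that a chain of objects, together with a bound on Hochschild homology, determines a smooth $\Z_2$-graded category up to rescaling. Fix $g \ge 2$ and put $m = 2g+1$.

\begin{definition} {\rm (Odd chains)}
Objects $X_1,\ldots,X_{2g}$ form an {\em odd chain} if
\[ \dim \Hom(X_i,X_j) = \max(2-|i-j|,0), \]
and the composition of non-zero morphisms $X_i \to X_{i\pm1} \to X_i$ is non-zero and odd.
\end{definition}

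These conditions determine the cohomological algebra. Indeed, after shifting the objects we may take the generators $\alpha_i: X_i \to X_{i+1}$ to be odd, and then the generators $\beta_i: X_{i+1}\to X_i$ are even. Rescaling the $\beta_i$ in turn, we arrange $\beta_i\alpha_i = \alpha_{i-1}\beta_{i-1}$. Every product of three generators vanishes, either by parity or because it lies in a zero morphism space. We call the resulting algebra $A$.

Let $S = \C[[x,y,z]]$, with maximal ideal $\m$. The group
\[ G = \{ (\zeta,\epsilon) \ | \ \zeta^m = \epsilon^2 = 1 \} \quad \text{acts by} \quad (x,y,z) \mapsto (\zeta x, \epsilon y, \zeta^{-1}\epsilon z) .\]
For an invariant $W \in \m^2$, let $\MF^G(W)$ be the $\Z_2$-graded dg category of equivariant matrix factorizations of finite rank.

\begin{theorem} \label{thm:rigid} {\rm (Uniqueness for odd chains)}
Let $\cA$ be split-generated by an odd chain of length $2g$. Suppose that $\cA$ is homologically smooth and $\dim HH_*(\cA) \le 2g+2$. Then for some $s \in \C^\times$
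\[ \cA \simeq \MF^G(y^2 + x^m + x^2z^2 + z^{2m})^{(s)} .\]
\end{theorem}

The proof occupies the rest of the section. We first show that every $A_\infty$ structure on $A$ comes from a potential, and then find a normal form for the potential.

\subsection{A family of chains}

Let $\Lambda$ be the exterior algebra on odd generators $\xi,\eta,\nu$ dual to $x,y,z$. The exponents of the generators give it a $\Z^3$-grading, the {\em multidegree}. The Hochschild-Kostant-Rosenberg (HKR) map identifies $HH^*(\Lambda)$, with its bracket, with formal polyvector fields in $x,y,z$.

\begin{proposition} \label{prop:model} {\rm (Minimal models, \cite{dy:mf,ef:hms,sh:fano})}
For $W \in \m^2$, the endomorphism algebra of the Koszul factorization of the residue field has a minimal model $\mu_W$ on $\Lambda$. It is equivariant for diagonal symmetries of $W$, and has the following properties.
\begin{enumerate}
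\item One has $\mu_W = \sum_{j \ge 0} \mu_{(j)}$, where $\mu_{(j)}$ is homogeneous of degree $j$ in the coefficients of $W$, and $\mu_{(0)}$ is the exterior product.
\item \label{degrees} A term of $\mu_W^d$ proportional to the product of the coefficients of monomials with exponents $I_1,\ldots,I_j$ lowers multidegree by $\sum I_a$, and satisfies
\[ d-2 = \sum_{a=1}^j (|I_a|-2) .\]
\item \label{hkr} The HKR class of $\mu_{(1)}$ is $W$, up to the signs of its monomials.
\end{enumerate}
\end{proposition}

To obtain this form of the result, write the differential of the factorization as the Koszul differential, of degree $1$, plus a term of degree $-1$ that depends linearly and torus-equivariantly on $W$. Apply homological perturbation, using a torus-equivariant contraction for $W=0$. The part of $\mu^d_W$ of order $j$ then has degree $2-d-2j$, and equivariance gives \eqref{degrees}.

For even $k \ge 2$ let $a(k) \in \{0,\ldots,m-1\}$ be the residue of $k$ modulo $m$. For a sequence $c = (c_2,c_4,\ldots)$ of complex numbers consider the invariant potential
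\[ W_c = y^2 + x^m + \sum_{k} c_k\, x^{a(k)}z^k . \]
Assign to $c_k$ the weight
\[ \wt(k) = 2k - 2\lfloor k/m \rfloor - 2 .\]
The weights are positive and strictly increasing.

Let $\cB_c$ be the minimal model of the full subcategory of $\MF^G(W_c)$ on the $2m$ twists of the residue field by characters of $G$. Its morphism spaces are the isotypic parts of $\Lambda$. Let $\cA_c \subset \cB_c$ be the full subcategory on the characters $\zeta^j$ with $j=1,\ldots,m-1$.

\begin{lemma} \label{lem:family}
The subcategory $\cA_c$ split-generates $\cB_c$, and its cohomological algebra is $A$. Its composition $\mu_c^d$ is a weighted homogeneous polynomial in $c$ of weight $d-2$. In particular $\cA_0$ is $A$ with no higher compositions.
\end{lemma}

\begin{proof}
Because of the term $y^2$, the morphism $\eta$ has non-zero square. So it is an odd isomorphism between the twists by $\zeta^j$ and $\zeta^j\epsilon$. The module $S/(W_c,y,z) = \C[x]/(x^m)$ is perfect over $S/(W_c)$, and so vanishes in the singularity category. Its composition factors are the twists by $\zeta^j$ for $j \in \Z_m$, each occurring once. Thus any $m-1$ of these generate the last, which proves generation.

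The morphisms in $\cA_c$ are spanned by $1,\xi,\eta\nu$ and $\xi\eta\nu$. In each of them the exponents of $\eta$ and $\nu$ agree. Since the objects form an interval rather than a cycle, the difference of the exponents of $\xi$ and $\nu$ is, up to a fixed sign, the difference of the indices of source and target. Therefore every non-zero operation in $\cA_c$ lowers all three exponents by the same amount.

Consider a term involving $c_{k_1},\ldots,c_{k_l}$, together with $u$ copies of $x^m$ and $v$ copies of $y^2$. Equality of the three amounts means
\[ 2v = \sum k_i, \quad u = \sum \lfloor k_i/m \rfloor . \]
Proposition \ref{prop:model} \eqref{degrees} now gives
\[ d-2 = (m-2)u + \sum (a(k_i)+k_i-2) = \sum \wt(k_i) .\]
For $d=2$ this forces $l=u=v=0$. So $\mu^2_c$ is the exterior product, and the objects form an odd chain.
\end{proof}

Let $\theta_k$ be the derivative of $\mu_c$ with respect to $c_k$ at $c=0$. It is an even Hochschild cocycle of $A$, of length $\wt(k)+2$.

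\begin{lemma} \label{lem:hh} {\rm (First order deformations)}
The even Hochschild cohomology of $A$ in length $d \ge 3$ is spanned by $\theta_k$ if $d = \wt(k)+2$ for some even $k \geq 2$, and vanishes otherwise.
\end{lemma}

\begin{proof}
We compute in the larger category $\cB_0$. By Lemma \ref{lem:family} and Morita invariance, restriction from its Hochschild complex to that of $A$ is a quasi-isomorphism. To a cochain of length $d$ that lowers multidegree by $(p,q,k)$ assign
\[ D = d - (1-2/m)p, \quad n = d-p-q-k .\]
Its parity is that of $n$. By Proposition \ref{prop:model} \eqref{degrees}, the part of the Hochschild differential given by $\mu_{(j)}$ preserves $k$, raises $D$ by one, and raises $D-n$ by $2j$. Since $p \le d$ we have $D \ge 2d/m$, so the cochains with a given value of $D$ form a finite-dimensional space. Hence the complex is a product over $k$, and the spectral sequence of the filtration by $D-n$ converges.

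We always have $k \ge -1$. A normalized cochain of $A$ with $k=-1$ has only copies of $\xi$ as inputs. It vanishes in length at least three, as there are no morphisms between objects that far apart. So we may assume $k \ge 0$.

The first page is $HH^*(\Lambda \rtimes G)$. By \cite[Section 4]{se:quartic} this is the invariant part of
\[ \bigoplus_{h \in G} \Sym((V^h)^*) \otimes \Lambda^*(V^h) \otimes \Lambda^{\rm top}(V/V^h), \quad V = \C^3 . \]
Since $m$ is odd, every $h \ne 1$ acts non-trivially on $z$. So all summands with $h \neq 1$ have $k=-1$. For $k \ge 0$ only invariant polyvector fields remain. By Proposition \ref{prop:model} \eqref{hkr} the next differential is the bracket with $\pm y^2 \pm x^m$. This is a Koszul differential, with cohomology
\[ \bigl( \C[x,z]/(x^{m-1}) \otimes \Lambda^*(\partial_z) \bigr)^G .\]
For given $k$, the even part vanishes if $k$ is odd, and is spanned by $x^{a(k)}z^k$ if $k$ is even. For $k=0$ this is the unit, which has length zero. For $k \ge 2$ it is, up to sign, the leading term of the derivative of $\mu_{W_c}$ with respect to $c_k$ at $c=0$. That derivative is a cocycle of $\cB_0$ restricting to $\theta_k$, and the lemma follows.
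\end{proof}

\begin{proposition} \label{prop:versal} {\rm (Every odd chain has a potential)}
Any minimal $\Z_2$-graded $A_\infty$ structure on $A$ is isomorphic to $\cA_c$ for some $c$.
\end{proposition}

\begin{proof}
Suppose that the given structure $\mu$ agrees with $\mu_c$ in lengths less than $d$, where $d \ge 3$. By the $A_\infty$ relations, $\mu^d - \mu^d_c$ is an even cocycle. If $d = \wt(k)+2$, then by Lemma \ref{lem:family} changing $c_k$ adds a multiple of $\theta_k$ to $\mu^d_c$ and does not affect shorter compositions. So by Lemma \ref{lem:hh} we may arrange, for any $d$, that $\mu^d-\mu^d_c$ is the coboundary of a cochain of length $d-1$. The corresponding gauge transformation makes the structures agree through length $d$. Each $c_k$ is changed at most once and the gauge transformations have increasing length, so the process converges.
\end{proof}

\subsection{Normal form for the potential}

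\begin{lemma} \label{lem:isol}
If $\cA_c$ is homologically smooth, then $W_c$ has an isolated singularity and $\cA_c \simeq \MF^G(W_c)$.
\end{lemma}

\begin{proof}
Let $E$ be an equivariant factorization. Up to shift and twist, the complexes of morphisms to $E$ from the objects of $\cB_c$ are the isotypic parts of $E/\m E$. They are finite-dimensional, so by smoothness they form a perfect $\cB_c$-module. Hence there is a morphism $E' \to E$, with $E'$ split-generated by $\cB_c$, whose cone is acyclic modulo $\m$. Such a factorization is contractible. Thus $\cB_c$ split-generates $\MF^G(W_c)$, and all morphism spaces in the latter have finite dimension.

By inducing to $G$, the same finiteness holds for non-equivariant factorizations. If $R = S/(W_c)$ were singular at a non-maximal prime $\mathfrak{p}$, then a high syzygy of $R/\mathfrak{p}$ would have stable endomorphism module with non-zero localization at $\mathfrak{p}$. This module would have infinite dimension, a contradiction.
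\end{proof}

For an isolated singularity with a finite abelian symmetry group, the category of equivariant factorizations is smooth, and by Dyckerhoff \cite{dy:mf} and Polishchuk-Vaintrob \cite{pv:mf}
\begin{equation} \label{eq:pv}
HH_*(\MF^G(W)) \cong \bigoplus_{h \in G} \bigl( \Jac(W|_{V^h}) \otimes \Lambda^{\rm top}(V^h)^* \bigr)^G .
\end{equation}
Here $\Jac$ denotes the Jacobian ring. Our group $G$ preserves the volume form, and the $2g$ elements $(\zeta,-1)$ with $\zeta \ne 1$ fix only the origin. So if $W_c$ has an isolated singularity,
\begin{equation} \label{eq:bound} \dim HH_*(\MF^G(W_c)) \ge 2g + \dim \Jac(W_c)^G .\end{equation}

\begin{lemma} \label{lem:normal}
Suppose that $W_c$ has an isolated singularity and that $\dim\Jac(W_c)^G \le 2$. Then $c_2 \ne 0$, and an equivariant change of coordinates takes $W_c$ to
\[ y^2 + x^m + c_2x^2z^2 + c'z^{2m}, \quad c' \ne 0. \]
\end{lemma}

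\begin{proof}
Write $W_c = y^2+P(x,z)$, so that $\Jac(W_c) = \Jac(P)$. The Hessian determinant of $P$ is invariant and spans the socle of $\Jac(P)$. In this proof $\m$ denotes the ideal $(x,z)$.

\step{Step 1: The coefficient $c_2$ is non-zero.}
Otherwise $P \in \m^5$, and the only possible monomial of degree five is $x^5$. Then $1$ and $x^2z^2$ are independent in $\Jac(P)/\m^5$, while the Hessian lies in $\m^6$. This gives three independent invariants, a contradiction.

\step{Step 2: Removal of the mixed terms.}
An invariant monomial involving both variables has even degree in $z$. Unless it is $x^2z^2$, it therefore has the form $xz^2f$, where $f \in \m^2$ transforms like $x$. Adding a multiple of $f$ to $x$ removes this monomial, and otherwise changes only terms of higher degree. By induction on the degree we reach
\[ P = c_2x^2z^2 + x^m\phi(x) + z^l\psi(z), \quad \phi(0)=1, \quad \psi(0) \ne 0 ,\]
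where $l$ is a positive multiple of $2m$. The last term is present because the singularity is isolated.

\step{Step 3: Removal of the units.}
For any $P$ of this form there are units $u,v$ with
\[ P_x = 2c_2xz^2 + x^{m-1}u, \quad P_z = 2c_2x^2z + z^{l-1}v .\]
Let $J = (P_x,P_z)$. Using $xzP_z$ and then $z^{l-2}P_x$ we find
\[ x^3z^2 \bigl( 1 - x^{m-4}z^{l-4}uv/4c_2^2 \bigr) \in \m^2J .\]
So $x^3z^2 \in \m^2J$, and using $x^2P_x$ gives $x^{m+1} \in \m^2J$. By symmetry $z^{l+1} \in \m^2J$.

Now interpolate linearly from $\phi,\psi$ to their constant terms, obtaining a family $P_t$. The derivative of $P_t$ in $t$ lies in $(x^{m+1},z^{l+1})$. By the formulas above it equals $v_t(P_t)$ for vector fields $v_t$ with coefficients in $\m^2$, polynomial in $t$ at each order. Average $v_t$ over $G$. The formal flow of $-v_t$ is then an equivariant change of coordinates taking $P$ to $x^m + c_2x^2z^2+c'z^l$, where $c' = \psi(0)$.

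\step{Step 4: The exponent $l$ is $2m$.}
The ring $\Jac(P)/(x) = \C[z]/(z^{l-1})$ is a proper quotient of $\Jac(P)$, so the socle maps to zero in it. If $l > 2m$, then $1$ and $z^{2m}$ are independent in the quotient. Together with the Hessian they would again give three independent invariants.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Proposition \ref{prop:versal}, applied to a minimal model of the chain, gives $\cA \simeq \cA_c$ for some $c$. By Lemma \ref{lem:isol}, \eqref{eq:bound} and Lemma \ref{lem:normal}, we may take $c$ to have exactly two non-zero entries, $c_2$ and $c_{2m}$. By Lemma \ref{lem:family}, rescaling by $s$ multiplies these by $s^2$ and $s^{4m-6}$. So it multiplies $c_2^m/c_{2m}$ by
\[ s^{6-2m} = s^{4-4g} . \]
Since $g \ge 2$, a rescaling makes this ratio equal to one. Multiplying $z$ by a constant then makes both coefficients equal to one.
\end{proof}

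\section{The Fukaya category of the surface} \label{sec:surface}

In this section we check the hypotheses of Theorem \ref{thm:rigid} for the moduli space and for the surface, and then give the application to mapping classes.

\subsection{Proof of the equivalence}

Let $g \ge 2$ and $w = \pm 8(g-2)i$. By Lemma \ref{lem:std}, $w$ is extremal for $N_{g-1}$ with its induced background class. Let $T = T_w \subset N_{g-1}$ be the torus of Corollary \ref{cor:torus}, of dimension $n = 3g-6$, and put
\[ \cF = \Fuk(N_g,w) \otimes \Cl_n .\]
The algebra $HF(T,T) \otimes \Cl_n \cong \Cl_{2n}$ is the endomorphism algebra of a graded vector space $U$ of dimension $2^n$. The functor $F_j$ maps it unitally to the endomorphisms of $F_jT$ in $\cF$. Hence there are objects $X_j \in D^\pi\cF$ with $F_jT \cong U \otimes X_j$. Comparing dimensions gives
\begin{equation} \label{eq:dims} \dim \Hom(X_i,X_j) = 2^{-n}\dim HF(F_iT,F_jT) .\end{equation}

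\begin{proposition} \label{prop:chain} {\rm (A chain of curves gives an odd chain)}
The objects $X_1,\ldots,X_{2g}$ form an odd chain that split-generates $\cF$.
\end{proposition}

\begin{proof}
The morphism spaces are computed by the Cerf relations. By Theorem \ref{thm:quilt},
\[ HF(F_iT,F_jT) \cong HF(T,L_i,L_j^t,T^t) .\]
For $|i-j|=1$ this group is $HF(T,T)$ by \eqref{eq:norm}, so $\Hom(X_i,X_j)$ has dimension one.

For $|i-j| \ge 2$ we use Lemma \ref{lem:cerf} \eqref{switch}. If $g=2$ the composition $L_i \circ L_j^t$ is empty. If $g \ge 3$ it is the image of the diagonal of $N_{g-2}$ under $F_{K \times K'}$. By Section \ref{sec:gen} and \eqref{eq:push}, it is then split-generated by products whose types have absolute value at most $8(g-3)$. These are orthogonal to $T \times T$. In both cases $\Hom(X_i,X_j) = 0$.

For $i=j$, the Lagrangian $F_iT$ is an $S^3$-bundle over an $n$-torus. So its cohomology has dimension at most $2^{n+1}$. Theorem \ref{thm:fuk} \eqref{oh} and \eqref{eq:dims} give $\dim\End(X_i) \le 2$.

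The algebra $\Cl_n$ has a non-degenerate graded symmetric trace of parity $n$. Its tensor product with the trace of Theorem \ref{thm:fuk} \eqref{duality} is a graded symmetric trace on $\cF$ of parity $3g-3+n$, which is odd. The perfect pairings pass to summands. Hence the composition of non-zero morphisms $X_i \to X_{i\pm1} \to X_i$ has non-zero trace, and so is non-zero and odd. Together with the identity it spans $\End(X_i)$. Thus the objects form an odd chain.

Finally, by Lemma \ref{lem:ext} we may take $\mathcal{S}_w = \{T \times T\}$ in Proposition \ref{prop:ind}. The first factors of the products \eqref{eq:gens} are then the branes $F_jT$, and these split-generate by Lemma \ref{lem:res}.
\end{proof}

\begin{lemma} \label{lem:surf}
The category $\Fuk(\Sigma_g)$ satisfies the hypotheses of Theorem \ref{thm:rigid}.
\end{lemma}

\begin{proof}
Take balanced representatives of $\gamma_1,\ldots,\gamma_{2g}$ with the non-trivial spin structures. The Floer cohomology of a curve with itself is $H^*(S^1)$, and that of two non-isotopic curves has rank equal to their geometric intersection number. By duality the curves form an odd chain. Such curves split-generate when a product of the positive Dehn twists along them is isotopic to the identity \cite{se:g2,ef:hms}, and here the chain relation provides this product.

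By the theorems of Seidel \cite{se:g2} for $g=2$ and Efimov \cite{ef:hms} for $g \ge 3$,
\[ \Fuk(\Sigma_g) \simeq \MF^{\Z_m}(v_1^m+v_2^m+v_3^m - v_1v_2v_3), \]
where $\Z_m$ acts with weights $(1,1,-2)$. The singularity is isolated, so the category is smooth. The Jacobian ring has a basis consisting of $1$, $v_1v_2v_3$ and the $v_i^j$ with $0<j<m$, of which only the first two are invariant. Each non-trivial group element fixes only the origin. So \eqref{eq:pv} gives $\dim HH_* = 2g+2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:gen} the category $\Fuk(N_g,w)$ is smooth. By Lemma \ref{lem:res}, Theorem \ref{thm:fuk} \eqref{duality} and Theorem \ref{thm:munoz}, its Hochschild homology has dimension $2g+2$. The same holds for $\cF$, since $\Cl_n$ is separable with one-dimensional Hochschild homology. By Proposition \ref{prop:chain} and Lemma \ref{lem:surf}, Theorem \ref{thm:rigid} applies to both $\cF$ and $\Fuk(\Sigma_g)$. Hence $\cF \simeq \Fuk(\Sigma_g)^{(s)}$ for some $s$. Tensoring with $\Cl_n$ proves the theorem, since $n \equiv g$ modulo two.
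\end{proof}

\subsection{Mapping classes from symplectomorphisms}

Assume $g \ge 3$. Let $\mathcal{D}$ be the split-closed derived Fukaya category of $\Sigma_g$ over the Novikov field, in which curves need not be balanced. Call an object {\em curve-like} if its endomorphism algebra is $H^*(S^1)$ and its Chern character is non-zero.

\begin{theorem} \label{thm:aus} {\rm (Spherical objects on surfaces, \cite{aus:sph})}
The category $\mathcal{D}$ is split-generated by a chain of $2g$ curves. Every curve-like object is isomorphic to a non-separating simple closed curve, its {\em support}, with a rank one local system. Each autoequivalence acts on the isotopy classes of supports by a unique element of $\Map(\Sigma_g)$.
\end{theorem}

We also use two standard facts from \cite{aus:sph}. Objects with non-isotopic supports have a morphism space of rank equal to the geometric intersection number. If supports $\delta,\delta'$ meet once, then the cone of a non-zero morphism from the first object to the second is supported on $t_\delta^{\pm1}(\delta')$, with a sign fixed by conventions.

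\begin{proof}[Proof of Theorem \ref{thm:map}]
We define $r$ by the action on supports, and compute it on the Humphries generators.

\step{Step 1: Definition of the homomorphism.}
For balanced curves, the area of a rigid polygon with $d$ inputs is a sum of terms depending on its corners, plus a fixed multiple of $d-2$. So after multiplying generators by powers of the Novikov variable, the balanced curves form a full subcategory of $\mathcal{D}$ that is a rescaling of the scalar extension of $\Fuk(\Sigma_g)$. This subcategory split-generates.

Twisted complexes and $A_\infty$ functors are carried along by rescaling. So Theorem \ref{thm:main} associates to objects and $A_\infty$ autoequivalences of $D^\pi\cF$ objects and autoequivalences of $\mathcal{D}$. Symplectomorphisms of $N_g$ act on $\cF$. Those isotopic to the identity act trivially, because they are Hamiltonian. Theorem \ref{thm:aus} now gives a homomorphism $r:\pi_0\Symp(N_g) \to \Map(\Sigma_g)$.

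\step{Step 2: The supports.}
Add to the chain the Humphries curve $\gamma_0$, which meets $\gamma_4$ once and misses the other curves. The twists along $\gamma_0,\ldots,\gamma_{2g}$ generate $\Map(\Sigma_g^\circ)$ \cite{fm:primer}. Normalize $L_0$ so that $L_4 \circ L_0^t = \Delta$, and define $X_0$ as before. Any two disjoint curves in the collection have connected complement. So the proof of Proposition \ref{prop:chain} shows that, for $i \neq j$, the dimension of $\Hom(X_i,X_j)$ is the intersection number of $\gamma_i$ and $\gamma_j$.

Each $X_j$ has Euler pairing $\pm 1$ with a neighbor, and so is curve-like. The supports $\delta_j$ have the same intersection numbers as the $\gamma_j$. After conjugating $r$ by a diffeomorphism we may assume $\delta_j = \gamma_j$ for $j \ge 1$. The complement of a neighborhood of the curves $\gamma_j$ with $j \ne 0,4$ is a pair of pants. So $\delta_0$ is isotopic to one of its two non-separating boundary curves. These are $\gamma_0$ and its image under the hyperelliptic involution preserving the chain. Conjugating by this involution if necessary, we have $\delta_0=\gamma_0$ as well.

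\step{Step 3: The twists.}
By \eqref{eq:push} and Lemma \ref{lem:ext}, the part of $L_j^t\circ L_j$ of type $w$ is a summand of a shift of $F_jT \times F_jT$. Apply Theorem \ref{thm:prod} \eqref{bimod} to the triangle of Theorem \ref{thm:tri} and insert $X_i$. We obtain an exact triangle
\[ Z \to X_i \to \tau_jX_i , \]
in which $Z$ is a sum of shifts of $X_j$. The object $\tau_jX_i$ is indecomposable.

If $\gamma_i$ and $\gamma_j$ are disjoint then the first map vanishes, so $Z=0$ and $\tau_jX_i \cong X_i$. If they meet once then $Z \ne 0$, because
\[ HF(T,L_i,L_j^t,L_j,L_i^t,T^t) \cong HF(T,T) \ne 0 .\]
Since $\Hom(X_j,X_i)$ has dimension one, indecomposability forces $Z$ to be a single shift of $X_j$ and the first map to be non-zero. For $i=j$, \eqref{eq:fix} shows that $\tau_jX_j$ is a shift of $X_j$.

It follows that $r(\tau_j)$ and $t_{\gamma_j}^{\pm1}$ agree on all the curves $\gamma_i$, with a sign independent of $i$ and $j$. A mapping class fixing each curve of the chain is trivial or the hyperelliptic involution, and the latter moves $\gamma_0$ since $g\ge3$. So $r(\tau_j) = t_{\gamma_j}^{\pm1}$.

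Thus the composition in the statement either maps every generator $t_{\gamma_j}$ to the corresponding twist on $\Sigma_g$, or maps every generator to its inverse. In the second case conjugate $r$ by a reflection of $\Sigma_g$ that preserves each $\gamma_j$. This completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{as:torus} M.~Abouzaid and I.~Smith. Homological mirror symmetry for the 4-torus. {\em Duke Math. J.} 152, 2010.

\bibitem{aus:sph} D.~Auroux and I.~Smith. Fukaya categories of surfaces, spherical objects and mapping class groups. {\em Forum Math. Sigma} 9, 2021.

\bibitem{bgm:symp} P.~Belmans, S.~Galkin, and S.~Mukhopadhyay. Graph potentials and symplectic geometry of moduli spaces of vector bundles. arXiv:2206.11584.

\bibitem{bgm:dec} P.~Belmans, S.~Galkin, and S.~Mukhopadhyay. Decompositions of moduli spaces of vector bundles and graph potentials. {\em Forum Math. Sigma} 11, 2023.

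\bibitem{cho} C.-H.~Cho. Products of Floer cohomology of torus fibers in toric Fano manifolds. {\em Comm. Math. Phys.} 260, 2005.

\bibitem{ds:faithful} A.~Daemi and C.~Scaduto. The mapping class group action on the odd character variety is faithful. Preprint, 2025.

\bibitem{ds:punct} A.~Daemi and C.~Scaduto. On symplectic aspects of $SU(2)$ character varieties for punctured surfaces. arXiv:2609.28907.

\bibitem{dy:mf} T.~Dyckerhoff. Compact generators in categories of matrix factorizations. {\em Duke Math. J.} 159, 2011.

\bibitem{ef:hms} A.~Efimov. Homological mirror symmetry for curves of higher genus. {\em Adv. Math.} 230, 2012.

\bibitem{fm:primer} B.~Farb and D.~Margalit. {\em A primer on mapping class groups}. Princeton University Press, 2012.

\bibitem{fk:der} A.~Fonarev and A.~Kuznetsov. Derived categories of curves as components of Fano manifolds. {\em J. London Math. Soc.} 97, 2018.

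\bibitem{km:sut} P.~Kronheimer and T.~Mrowka. Knots, sutures, and excision. {\em J. Differential Geom.} 84, 2010.

\bibitem{lp:torus} Y.~Lekili and T.~Perutz. Fukaya categories of the torus and Dehn surgery. {\em Proc. Natl. Acad. Sci. USA} 108, 2011.

\bibitem{lu:mod} Y.~Lekili and K.~Ueda. Homological mirror symmetry for Milnor fibers via moduli of $A_\infty$-structures. {\em J. Topol.} 15, 2022.

\bibitem{mww} S.~Ma'u, K.~Wehrheim, and C.~Woodward. $A_\infty$ functors for Lagrangian correspondences. {\em Selecta Math.} 24, 2018.

\bibitem{mu:ring} V.~Mu\~noz. Ring structure of the Floer cohomology of $\Sigma\times S^1$. {\em Topology} 38, 1999.

\bibitem{mu:qh} V.~Mu\~noz. Quantum cohomology of the moduli space of stable bundles over a Riemann surface. {\em Duke Math. J.} 98, 1999.

\bibitem{na:der} M.~S.~Narasimhan. Derived categories of moduli spaces of vector bundles on curves. {\em J. Geom. Phys.} 122, 2017.

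\bibitem{oh:ss} Y.-G.~Oh. Floer cohomology, spectral sequences, and the Maslov class of Lagrangian embeddings. {\em Internat. Math. Res. Notices}, 1996.

\bibitem{pv:mf} A.~Polishchuk and A.~Vaintrob. Chern characters and Hirzebruch-Riemann-Roch formula for matrix factorizations. {\em Duke Math. J.} 161, 2012.

\bibitem{se:g2} P.~Seidel. Homological mirror symmetry for the genus two curve. {\em J. Algebraic Geom.} 20, 2011.

\bibitem{se:quartic} P.~Seidel. Homological mirror symmetry for the quartic surface. {\em Mem. Amer. Math. Soc.} 236, 2015.

\bibitem{sh:fano} N.~Sheridan. On the Fukaya category of a Fano hypersurface in projective space. {\em Publ. Math. IH\'ES} 124, 2016.

\bibitem{sm:qu} I.~Smith. Floer cohomology and pencils of quadrics. {\em Invent. Math.} 189, 2012.

\bibitem{tt:bgmn} J.~Tevelev and S.~Torres. The BGMN conjecture via stable pairs. {\em Duke Math. J.} 173, 2024.

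\bibitem{ww:comp} K.~Wehrheim and C.~Woodward. Floer cohomology and geometric composition of Lagrangian correspondences. {\em Adv. Math.} 230, 2012.

\bibitem{ww:tri} K.~Wehrheim and C.~Woodward. Exact triangle for fibered Dehn twists. {\em Res. Math. Sci.} 3, 2016.

\bibitem{ww:field} K.~Wehrheim and C.~Woodward. Floer field theory for coprime rank and degree. {\em Indiana Univ. Math. J.} 69, 2020.

\bibitem{ww:tangles} K.~Wehrheim and C.~Woodward. Floer field theory for tangles. arXiv:1503.07615.

\end{thebibliography}

\end{document}
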